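\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{An integral analog of Zariski's Theorem for arbitrary arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For complex hyperplane arrangements of rank at least three, we prove that the
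order of the monodromy on the first integral homology of the Milnor fiber is
bounded by an absolute constant. This order divides $60$ once $2$ is inverted,
and it divides $3$ in rank at least four. It follows that the first homology is
torsion--free, with trivial monodromy, whenever the number of hyperplanes is
prime to $30$ (prime to $3$, in rank at least four), whatever the singularities
are. The same holds as soon as half of the pairs of hyperplanes meet in flats of
multiplicity two. We give related results for Alexander covers, and for local
systems of any rank over any field.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\A=\{H_1,\dots,H_n\}$ be a central complex arrangement of rank $r\ge 3$,
with reduced equation $f=0$, Milnor fiber $F=f^{-1}(1)$ and monodromy
$h\colon F\to F$. We identify a flat of $\A$ with the set of hyperplanes
containing it, and denote by $m_P$ the multiplicity of a rank two flat $P$. In a
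generic plane section, these flats become the multiple points of a line
arrangement. The following consequence of Zariski's Theorem \cite{Z} is classical.

\begin{theorem}\label{thm=zar}
If $m_P=2$ for all $P$, then $H_1(F,\Z)$ is free of rank $n-1$, and $h$ acts
trivially on it.
\end{theorem}

Choudary, Dimca and Papadima \cite[Section 3]{CDP} extended this to line
arrangements which are nodal away from one line, and to their higher dimensional
analogs. They also pointed out the open problem of the torsion--freeness of
$H_1(F,\Z)$ in general.

Neither conclusion of Theorem \ref{thm=zar} holds for all arrangements. The
monodromy on $H_1(F,\C)$ has order $3$ for the reflection arrangements $A_3$ and
$D_4$, and order $4$ for the Hessian arrangement, see \cite{PS}. Yoshinaga
\cite{Yo} found $2$--torsion in $H_1(F,\Z)$, for an arrangement with $r=3$ and
$n=16$. Every prime occurs as a torsion order, if one allows non-reduced equations
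\cite{CDS} or higher homology groups \cite{DS}. The usual positive results impose
conditions on the multiplicities along some line, or on the graph of double
points; see \cite{Li, CDO, Wi, SS}.

In this paper we ask how much of Theorem \ref{thm=zar} survives, over $\Z$, when
{\em nothing} is assumed about the singularities. A priori one only has $h^n=\id$,
and in rank $2$ the order of $h_*$ is exactly $n$, for $n\ge 3$. Our main result
says that from rank $3$ on, this order is bounded independently of the
arrangement. Let
\[
\Psi(t)=(t-1)(t+1)(t^2+t+1)(t^2+1)(t^4+t^3+t^2+t+1)
\]
be the least common multiple of the polynomials $t^m-1$, $m\le 5$. It divides
$t^{60}-1$.

\begin{theorem}\label{thm=main}
Let $\A$ be any arrangement of rank $r\ge 3$.
\begin{itemize}
\item[\rm(i)] $(h_*-1)\Psi(h_*)=0$ on $H_1(F,\Z)$.
\item[\rm(ii)] $\Psi(h_*)=0$ on $H_1(F,\Z[\frac12])$. In particular
$h_*^{60}=\id$ on this group.
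\item[\rm(iii)] There is an absolute constant $e$ such that
$h_*^{15\cdot 2^e}=\id$ on $H_1(F,\Z)$.
\item[\rm(iv)] If $r\ge 4$, then $h_*^3=\id$ on $H_1(F,\Z)$.
\end{itemize}
\end{theorem}

Part (iv) is optimal, as $D_4$ shows. The theorem settles the torsion--freeness
problem for a set of values of $n$ of positive density.

\begin{corollary}\label{cor=free}
Assume that $r\ge 3$ and $n$ is prime to $30$, or that $r\ge 4$ and $n$ is prime
to $3$. Then $H_1(F,\Z)$ is free of rank $n-1$, and $h$ acts trivially on it.
\end{corollary}

For the other values of $n$, half of Zariski's hypothesis is enough.

\begin{theorem}\label{thm=half}
If at least half of the pairs of hyperplanes of $\A$ span flats of multiplicity
$2$, then $H_1(F,\Z)$ is free of rank $n-1$, and $h$ acts trivially on it.
\end{theorem}

These results rest on the fact that points of multiplicity at least $6$ are
always too few to create twisted first homology. Here are two more forms of it.
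As in \cite[Section 4]{CDP}, the {\em Alexander cover} $E$ of an affine line
arrangement is the $\Z$--cover of the complement obtained by sending all
meridians to $1$.

\begin{theorem}\label{thm=alex}
For any arrangement of lines in $\C^2$ which are neither all concurrent nor all
parallel, the $\Z[t^{\pm1}]$--module $H_1(E,\Z)$ is annihilated by $(t-1)\Psi(t)$.
\end{theorem}

\begin{theorem}\label{thm=loc}
Let $\LL$ be a local system of finite dimensional vector spaces, over an
arbitrary field, on the complement $U$ of a non-concurrent line arrangement in
$\PP^2$. Assume that $1$ is not an eigenvalue of the monodromy around any line,
nor of the total turn around any point of multiplicity $3$, $4$ or $5$. Then
$H^1(U,\LL)=0$.
\end{theorem}

The eigenvalues of the complex monodromy of line arrangements are the subject of
a recent preprint by Xie, Yu and Zheng \cite{XYZ}. We claim no novelty for the
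consequence of Theorem \ref{thm=main} that these eigenvalues have order at most
$5$. Results over $\C$ do not see the torsion of $H_1(F,\Z)$, nor the action of
$h$ on it, and these are our concern here.

In Section \ref{sec:small} we combine two known tools. One is the Hodge index
argument from Nori's proof \cite{No} of Zariski's conjecture, which is insensitive
to the coefficients. The other is an inequality of Miyaoka--Yau type, due to
Langer \cite{La}, Panov \cite{Pa} and de Borbon--Panov \cite{BP}. This gives
Theorems \ref{thm=alex}, \ref{thm=loc} and \ref{thm=main}(i). In Section
\ref{sec:color} we show that the extra factor $t-1$ is governed by modular
resonance, in the sense of Papadima and Suciu \cite{PS}, with strong divisibility
conditions on the multiplicities, and we exclude such resonance. Section
\ref{sec:rank} treats higher rank.

\begin{remark}\label{rem=open}
Our results fall short of a combinatorial formula for $H_1(F,\Z)$, or even for
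$b_1(F)$. We do not decide whether the last factor of $\Psi$ is needed (the others
are, by the examples above), nor whether odd torsion occurs outside the range of
Corollary \ref{cor=free}. We do not make the constant $e$ explicit.
\end{remark}

\section{Branched covers and points of small multiplicity}
\label{sec:small}

\subsection{The set-up}\label{subsec=frame}

Let $H_1,\dots,H_n$ be lines in $\PP^2$ with no common point, and let $H_0$ be a
further line, the line at infinity. Set $M=\PP^2\setminus\bigcup_{i\ge 0}H_i$ and
$\pi=\pi_1(M)$. Multiple points, multiplicities and meridians will always refer to
$H_1,\dots,H_n$ only. We write $i\in P$ when $H_i$ passes through $P$.

Let $\nu\colon\pi\to\Z$ send all meridians to $1$, and let $N$ be its kernel. Then
$A=H_1(E,\Z)=N/[N,N]$ is a finitely generated module over $\Lambda=\Z[t^{\pm1}]$.
Fix a meridian $x$ and define $c\colon\pi\to A$ by $c(g)=[g\,x^{-\nu(g)}]$. Then
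\[
c(gg')=c(g)+t^{\nu(g)}c(g'),\qquad c(N)=A .
\]
For a multiple point $P\notin H_0$, let $\pi_P\subset\pi$ be the image of the
local fundamental group, for any choice of a base path. It is generated by local
meridians $x_i$, $i\in P$, whose product $z_P$, the total turn, is central in
$\pi_P$. From $c(z_Pg)=c(gz_P)$ we get
\begin{equation}\label{eq=local}
(t^{m_P}-1)\,c(g)=(t^{\nu(g)}-1)\,c(z_P),\quad\text{for } g\in\pi_P .
\end{equation}
In particular, $t^{m_P}-1$ annihilates $c(N\cap\pi_P)$. If $m_P=2$, then $\pi_P$
is abelian, and $t-1$ already annihilates $c(N\cap\pi_P)$.

Given a central arrangement $\A$ of rank at least $3$, we apply this to its trace
on a generic affine plane. We call this the {\em Milnor case}. No multiple point
lies on $H_0$. By the theorem of Zariski and Hamm--L\^e \cite{HL}, $\pi$ is the
fundamental group of the complement of $\A$, and $\nu=f_\sharp$. Hence
$A=H_1(F,\Z)$, with $t$ acting as the monodromy, and $t^n=1$ on $A$. The Wang
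sequence gives
\begin{equation}\label{eq=coinv}
A/(t-1)A\cong\Z^{n-1}.
\end{equation}

Returning to the general case, let $B$ be a set of multiple points which contains
all those lying on $H_0$. Let $X$ be the blow-up of $\PP^2$ at $B$, and let $D_i$
be the strict transform of $H_i$. Then
\begin{equation}\label{eq=square}
\Big(\sum_{i=1}^n w_iD_i\Big)^2=W^2-\sum_{P\in B}w_P^2,\quad\text{where}\quad
W=\sum_{i=1}^nw_i,\quad w_P=\sum_{i\in P}w_i .
\end{equation}
We say that $B$ is {\em sparse} if \eqref{eq=square} is positive for some rational
weights $w_i\ge 0$. This is the case if $\sum_{P\in B}m_P^2<n^2$.

The next result is Nori's argument \cite{No}, in the form we need.

\begin{prop}\label{prop=nori}
Let $B$ be sparse, let $\phi\colon\pi\to G$ be a surjection onto a finite group,
and let $\Omega$ be a $G$--set. Let $\sigma$ be a map from the set of images of
meridians to $\Omega$, such that $\sigma(gyg^{-1})=g\sigma(y)$. Assume that, for
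each multiple point $P\notin B$, all local meridians at $P$ give the same value of
$\sigma$. Then some value of $\sigma$ is fixed by $G$.
\end{prop}

\begin{proof}
Let $Y\to X$ be the normal projective $G$--cover which extends the cover of $M$
defined by $\phi$. There is an effective divisor $Z$, supported on
$D=D_1\cup\dots\cup D_n$, with connected support and $Z^2>0$. The connected
components of its pull-back to $Y$ are Cartier divisors, transitively permuted by
$G$, so each has positive square. By the Hodge index theorem on a resolution of
$Y$, two such divisors cannot be disjoint. Thus the preimage of $Z$ is connected.

Let $y\in Y$ lie over $q\in D$. The stabilizer of $y$ is the image of the local
fundamental group at $q$. If $q$ is a smooth point of $D$, then $X\setminus M$ has
normal crossings at $q$. The local group is then abelian, and the meridian of $D$
gives a well-defined element of the stabilizer. Otherwise $q$ is a multiple point
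outside $B$. In both cases, evaluating $\sigma$ on a local meridian of $D$ gives a
well-defined point of $\Omega$. The resulting map from the preimage of $D$ to
$\Omega$ is locally constant and $G$--equivariant. Its value on the preimage of
$Z$ is therefore fixed by $G$.
\end{proof}

\begin{corollary}\label{cor=ann}
Let $B$ be sparse, and let $\Theta\in\Lambda$ annihilate $c(N\cap\pi_P)$ for all
multiple points $P\notin B$. Then $(t-1)\Theta A=0$.
\end{corollary}

\begin{proof}
Finitely generated $\Lambda$--modules are residually finite, so it is enough to
treat a finite quotient module $V$ of $A$. Choose $d\ge 1$ with $t^d=1$ on $V$.
Let $G$ be the image of the homomorphism
\[
\phi\colon\pi\to V\rtimes\Z/d,\qquad \phi(g)=(\Theta c(g),\nu(g)).
\]
It contains $\Theta V$. For $P\notin B$ we have $\phi(N\cap\pi_P)=1$, so all local
meridians at $P$ have the same image. Apply Proposition \ref{prop=nori} to the
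conjugation action on $\Omega=G$, with $\sigma$ the inclusion. We find a meridian
whose image is central in $G$. It acts on $\Theta V$ by $t$, whence
$(t-1)\Theta V=0$.
\end{proof}

\subsection{An inequality of Miyaoka--Yau type}\label{subsec=my}

For $r=3$ the following inequality is due to Langer \cite{La} (equal weights) and
Panov \cite{Pa}; the general case is in \cite{BP}. For the reader's convenience we
include the short proof by balanced metrics, compare \cite{Ba, BP}.

\begin{prop}\label{prop=my}
Give positive weights $w_i$, of sum $W$, to the hyperplanes of a central
arrangement of rank $r$. Assume that each flat of rank $k$ has weight at most
$kW/r$, for all $k$. Then, for any set $B$ of rank two flats,
\begin{equation}\label{eq=my}
\sum_{P\in B}\Big(\frac{w_P^2}{2}-\sum_{i\in P}w_i^2\Big)\le
\frac{W^2}{r}-\sum_{i=1}^nw_i^2 .
\end{equation}
\end{prop}

\begin{proof}
View the defining forms as vectors $l_i$ spanning $\C^r$. By Edmonds' description
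of the matroid polytope, $(rw_i/W)_i$ is a convex combination of indicator vectors
of bases. Hadamard's inequality then shows that
$g\mapsto\sum w_i\log\|gl_i\|$ is bounded below on $SL_r(\C)$. So its gradient,
for a right invariant metric, takes arbitrarily small values. This gradient is
$S-(W/r)\id$, where $S=\sum w_i\Pi_i$ and $\Pi_i$ is the orthogonal projection onto
$\C gl_i$. Thus $\tr S^2$ can be made arbitrarily close to $W^2/r$.

Set $S_P=\sum_{i\in P}w_i\Pi_i$. Summing over all rank two flats, we have
\[
\tr S^2-\sum_iw_i^2=\sum_P\Big(\tr S_P^2-\sum_{i\in P}w_i^2\Big).
\]
Each term on the right is non-negative, since $\tr\Pi_i\Pi_j\ge0$. Moreover
$\tr S_P^2\ge w_P^2/2$, since $S_P$ has rank $2$ and trace $w_P$.
\end{proof}

\begin{lemma}\label{lem=six}
If every point of $B\setminus H_0$ has multiplicity at least $6$, then
$\sum_{P\in B}m_P^2<n^2$.
\end{lemma}

\begin{proof}
Assume first that all multiplicities are at most $2n/3$. With unit weights,
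\eqref{eq=my} reads $\sum_B(m_P^2/2-m_P)+n\le n^2/3$. For $P\notin H_0$ we have
$m_P^2/3\le m_P^2/2-m_P$. For $P\in H_0$ we have $m_P^2/3<(m_P^2/2-m_P)+m_P$, and
the multiplicities of these points add up to at most $n$. Summing gives the claim.

Assume now that a point $O$ lies on $k>2n/3$ lines. Set $u=n-k$, so that $u\ge1$
and $k\ge 2u+1$. For $P\in B\setminus\{O\}$, let $a=a_P$ be the number of lines
through $P$ which miss $O$. Then $m_P\le a+1$ and $\sum a(a-1)\le u(u-1)$. If
$P\notin H_0$, then $a\ge5$, so $(a+1)^2\le\frac95a(a-1)$. If $P\in H_0$, then
$(a+1)^2\le a(a-1)+4a$, and these values of $a$ add up to at most $u$. Therefore
\[
n^2-\sum_Bm_P^2\ \ge\ u^2+2uk-\tfrac95u(u-1)-4u
\ =\ u\big(2k-\tfrac45u-\tfrac{11}5\big)\ >\ 0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm=alex} and \ref{thm=main}(i)}

Let $B$ consist of the multiple points on $H_0$ and of the points of multiplicity
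at least $6$. It is sparse, by Lemma \ref{lem=six}. For $P\notin B$, the
polynomial $t^{m_P}-1$ divides $\Psi$. So $(t-1)\Psi A=0$, by \eqref{eq=local} and
Corollary \ref{cor=ann}. Theorem \ref{thm=main}(i) is the Milnor case.

\subsection{Proof of Theorem \ref{thm=loc}}

Take $H_0$ generic, so that $\pi$ surjects onto $\pi_1(U)$. A non-zero class in
$H^1(U,\LL)$ gives an affine action of $\pi$ on a vector space $V$, without fixed
point, whose linear part is the monodromy of $\LL$. Each meridian, and each $z_P$
with $3\le m_P\le5$, has a unique fixed point. In a finite set of meridians
generating $\pi$, two have distinct fixed points.

The action is defined over a finitely generated domain $R$, in which we may assume
that $\det(1-g)$ is invertible, for the linear parts $g$ of the above elements.
The maximal ideals of $R$ have finite residue fields and zero intersection.
Reducing modulo a suitable one, we may assume that $V$ is finite, keeping all the
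properties just listed.

Let $\sigma$ assign to a meridian its fixed point in $\Omega=V$. At a double point
the two meridians commute, so they have the same fixed point. If $3\le m_P\le5$,
the fixed point of the central element $z_P$ is fixed by all of $\pi_P$. By Lemma
\ref{lem=six} and Proposition \ref{prop=nori}, $\pi$ has a fixed point, a
contradiction.

\section{Colorings and the order of the integral monodromy}
\label{sec:color}

From now on we are in the Milnor case. The following notion is the usual
description of the $1$--cocycles of the modular Aomoto complex, compare \cite{PS}.

\begin{definition}\label{def=col}
Let $p$ be a prime. A {\em $p$--coloring} of $\A$ is a non-constant family of
colors $\gamma_1,\dots,\gamma_n\in\FF_p$ such that
\begin{equation}\label{eq=col}
m_P\gamma_i=\sum_{j\in P}\gamma_j,\quad\text{for all multiple points $P$ and all }
i\in P .
\end{equation}
A point is {\em mixed} if the lines through it do not all have the same color.
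\end{definition}

By \eqref{eq=col}, a mixed point satisfies $m_P\ge3$ and $p\mid m_P$. Adding a
constant to all colors preserves \eqref{eq=col}.

\begin{lemma}\label{lem=tocol}
Let $\Theta\in\Z[t]$ be divisible by $t-1$, with $(t-1)\Theta A=0$. Assume that
there is a surjection $\lambda\colon\Theta A\to\FF_p$. Then $\A$ has a
$p$--coloring with the following property: if $P$ is mixed and $q$ is the largest
power of $p$ dividing $m_P$, then $t^q-1$ does not divide $\Theta$.
\end{lemma}

\begin{proof}
Since $t$ acts trivially on $\Theta A$, the map
$\gamma=\lambda\Theta c\colon\pi\to\FF_p$ is a homomorphism. It is non-zero on
$N$, so its values $\gamma_i$ on the meridians are not all equal. Take $g=x_i$ in
\eqref{eq=local}, multiply by $\Theta/(t-1)$ and apply $\lambda$. This gives
\eqref{eq=col}.

Write $t^{m_P}-1=(t^q-1)Q(t)$, where $Q(1)=m_P/q$ is prime to $p$. If $t^q-1$
divides $\Theta$, then $Q\Theta$ annihilates $c(N\cap\pi_P)$. Hence $\gamma$
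vanishes on $N\cap\pi_P$, and $P$ is not mixed.
\end{proof}

\subsection{One color against the others}\label{subsec=two}

Given a $p$--coloring, let $C$ be a non-empty color class and $R$ its complement.
Set $n_1=|R|$ and $n_2=|C|$. A {\em crossing} is a multiple point lying on lines
from both $R$ and $C$. We denote by $a$ and $b$ the numbers of its lines in $R$
and in $C$ respectively. Sums involving $a$ and $b$ are taken over all crossings.
Counting pairs of lines, we get
\begin{equation}\label{eq=count}
\sum ab=n_1n_2,\qquad \sum a(a-1)\le n_1^2,\qquad \sum b(b-1)\le n_2^2 .
\end{equation}

\begin{lemma}\label{lem=two}
\begin{itemize}
\item[\rm(i)] At every crossing, $a\ge2$.
\item[\rm(ii)] Every proper flat of $\A$ has fewer than $n_1$ elements.
\item[\rm(iii)] If the mixed points satisfy $\sum m_P^2<n^2$, then $C$ may be
chosen so that $n_2>n_1$.
\end{itemize}
\end{lemma}

\begin{proof}
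(i) Normalize the color of $C$ to be $0$. The $a$ lines from $R$ have non-zero
colors, and these add up to $0$ by \eqref{eq=col}.

(ii) Let $T$ be a proper flat. If $R\subset T$, a hyperplane outside $T$ and a
hyperplane from $R$ span a crossing with $a=1$, which is impossible. So there is
$H\in R\setminus T$. The elements of $C\cap T$ span distinct crossings with $H$,
and by (i) each of these contains a further element of $R\setminus T$. Hence
$|C\cap T|<|R\setminus T|$, that is, $|T|<n_1$.

(iii) Blow up the mixed points. Then $(\sum D_i)^2>0$, and lines of different
colors become disjoint. So some color class $C$ has positive square, which means
that $\beta:=\sum b^2<n_2^2$. By the Cauchy--Schwarz inequality,
$\sum a^2\ge n_1^2n_2^2/\beta$. If $n_2\le n_1$, then $\beta<n_2^2\le n_1n_2$, and
\[
\sum(a+b)^2\ \ge\ 2n_1n_2+\beta+\frac{n_1^2n_2^2}{\beta}\ >\ 2n_1n_2+n_2^2+n_1^2=n^2,
\]
a contradiction.
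\end{proof}

\begin{prop}\label{prop=odd}
Let $p$ be odd. Set $q=9$ if $p=3$, $q=25$ if $p=5$, and $q=p$ otherwise. There is
no $p$--coloring whose mixed points all have multiplicity divisible by $q$.
\end{prop}

\begin{proof}
Suppose there is one. By taking a generic section, we may assume $r=3$. By Lemmas
\ref{lem=six} and \ref{lem=two}(iii), we may choose $C$ with $s:=n_2/n_1>1$. We
normalize its color to be $0$.

Give weight $1/n_1$ to the lines of $R$, and weight $3/(2n_2)$ to those of $C$.
Then $W=5/2$. By Lemma \ref{lem=two}, lines have weight at most $1/2$ and points
have weight less than $3/2$. So Proposition \ref{prop=my} applies to the set of
crossings. For a crossing, set
\[
\mu=\frac{ab}{n_1n_2},\qquad \rho=\frac{sa}{b},\qquad
g=\frac12\Big(1-\frac2a\Big)\rho+\frac98\Big(1-\frac2b\Big)\frac1\rho .
\]
Its contribution to the left side of \eqref{eq=my} is $\mu(\frac32+g)$. Since
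$\sum\mu=1$ and $W^2/3=25/12$, we obtain
\begin{equation}\label{eq=upper}
\sum\mu g<\frac7{12}.
\end{equation}
We will prove the opposite inequality. Note that $a+b\ge7$. Set $s_0=9/2$ if
$p=3$, and $s_0=14/5$ if $p\ge5$.

\medskip
{\em Case $s\le s_0$.} We check that $g>7/12$ at every crossing.
\begin{itemize}
\item If $a=2$, then $g=9(b-2)/(16s)$. For $p=3$ we have $b\ge7$, so $g\ge5/8$.
For $p\ge5$ we have $b\ge5$, so $g\ge135/224$.
\item If $a,b\ge3$, then
$g\ge\frac32\sqrt{(1-2/a)(1-2/b)}\ge\frac32\sqrt{1/6}>0.61$.
\item If $b=2$, then $a\ge5$ and $\rho>5/2$, so $g>3/4$.
\item If $b=1$, then $a\ge6$ and $\rho>6$, so $g>2-3/16$.
\end{itemize}

{\em Case $s>s_0$.} Let $0\le\delta\le1$. Give an ordered pair of lines from $R$
the cost $1+\delta$ if their colors are opposite, $1-\delta$ if their colors are
equal, and $1$ otherwise. The first two possibilities exclude each other, since
$p$ is odd. If $k_\gamma$ lines of $R$ have color $\gamma$, then
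$\sum k_\gamma k_{-\gamma}\le\sum k_\gamma^2$. So the total cost of all pairs is at
most $n_1^2$. Let $\kappa a^2$ be the total cost of the ordered pairs of distinct
lines from $R$ through a given crossing. Since $\mu\rho=a^2/n_1^2$, we get
$\sum\mu\kappa\rho\le1$.

To contradict \eqref{eq=upper}, it is now enough to find $\delta$ and $\eta>0$
such that, at every crossing,
\begin{equation}\label{eq=goal}
g':=g+\eta\kappa\rho\ \ge\ \frac7{12}+\eta .
\end{equation}
With $\alpha=\frac12(1-\frac2a)+\eta\kappa$, we have
\begin{equation}\label{eq=forms}
g'=\alpha\rho+\frac98\Big(1-\frac2b\Big)\frac1\rho
=\alpha\rho+\frac9{8\rho}-\frac9{4sa}.
\end{equation}
If $a=2$, the two colors are opposite, so $\kappa=(1+\delta)/2$.

For $p=3$, take $\delta=\eta=1/2$. The right side of \eqref{eq=goal} is $13/12$,
and always $\kappa\ge(a-1)/(2a)$.
\begin{itemize}
\item If $a=2$, then $\alpha=3/8$ and $b\ge7$, so
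$g'\ge2\sqrt{\frac38\cdot\frac{45}{56}}>1.09$.
\item If $a=3$, then $\alpha\ge1/3$, and $b=6$ or $b\ge15$. For $b=6$ we have
$\rho>9/4$, so $g'\ge\rho/3+3/(4\rho)>13/12$. For $b\ge15$ we have
$g'\ge2\sqrt{13/40}>1.14$.
\item If $a\ge4$, then $\alpha\ge7/16$, and the last expression in
\eqref{eq=forms} gives $g'\ge2\sqrt{63/128}-1/8>1.27$.
\end{itemize}

For $p\ge5$, take $\delta=1$ and $\eta=3/10$. The right side of \eqref{eq=goal} is
$53/60<0.89$. If $a=3$ or $4$, the $a$ colors are non-zero with zero sum, hence
not all equal. This gives $\kappa\ge4/9$ and $\kappa\ge3/8$ respectively. It
follows that $\alpha\ge3/10$ for all $a\ge2$.
\begin{itemize}
\item If $b\ge5$, then $g'\ge2\sqrt{\frac3{10}\cdot\frac{27}{40}}=0.9$.
\item If $a\ge4$, then $g'\ge2\sqrt{27/80}-45/224>0.96$.
\item Otherwise $(a,b)=(3,4)$ and $\rho>2.1$, so
$g'\ge3\rho/10+9/(16\rho)>0.89$.
\end{itemize}
Thus \eqref{eq=goal} holds in all cases.
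\end{proof}

For $p=2$ opposite colors coincide, and we argue differently. We use the complex
Szemer\'edi--Trotter theorem of T\'oth \cite{To} and Zahl \cite{Za}: there is a
constant $C_0$ such that, for any $n$ lines in $\C^2$ and any $k\ge2$, at most
$C_0(n^2/k^3+n/k)$ points lie on $k$ or more of the lines. Summing over dyadic
ranges, we find an absolute constant $C_1$ such that, for $0<\epsilon\le1/2$,
\begin{equation}\label{eq=st}
\sum_{1/\epsilon\le m_P\le\epsilon n}m_P^2\ \le\ C_1\epsilon n^2 .
\end{equation}

\begin{prop}\label{prop=two}
There is an absolute constant $m_0$ such that every $2$--coloring has a mixed
point of multiplicity less than $m_0$.
\end{prop}

\begin{proof}
Fix $\epsilon\le 1/2$ with $2\sqrt{2C_1\epsilon}\le1/4$. Suppose that all mixed
points have multiplicity at least $m_0$, where $m_0\ge2/\epsilon$ is large in
terms of $\epsilon$. Let $C$ be the larger of the two color classes. By Lemma
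\ref{lem=two}, every crossing has $a,b\ge2$ and $a+b<n_1$. In particular
$n_2\ge n_1>m_0$. By \eqref{eq=count}, $\sum a^2\le2n_1^2$ and
$\sum b^2\le2n_2^2$.

Call a crossing heavy if $a>\epsilon n_1$ or $b>\epsilon n_2$. The other crossings
satisfy $1/\epsilon\le a\le\epsilon n_1$ or $1/\epsilon\le b\le\epsilon n_2$.
Apply \eqref{eq=st} to $R$ and to $C$, and use the Cauchy--Schwarz inequality. We
see that these other crossings contribute at most
$2\sqrt{2C_1\epsilon}\,n_1n_2\le n_1n_2/4$ to $\sum ab$.

By the Szemer\'edi--Trotter theorem again, the number $k$ of heavy crossings is
bounded in terms of $\epsilon$. Two points share at most one line, so
\[
\sum_{\rm heavy}\Big(\frac a{n_1}+\frac b{n_2}\Big)\le2+\frac{k^2}{n_1}\le\frac52,
\]
for $m_0$ large. Every crossing has $a/n_1+b/n_2<1$, whence
$ab/(n_1n_2)\le\frac14(a/n_1+b/n_2)$. So the heavy crossings contribute at most
$\frac58n_1n_2$ to $\sum ab$. This contradicts \eqref{eq=count}.
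\end{proof}

\subsection{Proof of Theorem \ref{thm=main}(ii) and (iii)}

We know that $(t-1)\Psi A=0$. Suppose that $\Psi A$ surjects onto $\FF_p$, with $p$
odd. Lemma \ref{lem=tocol} gives a $p$--coloring in which the multiplicity of each
mixed point is divisible by a power of $p$ larger than $5$. This contradicts
Proposition \ref{prop=odd}. So the finitely generated abelian group $\Psi A$ is a
finite $2$--group, which proves (ii).

Choose $e\ge2$ with $2^e\ge m_0$, and set $\Theta=t^{15\cdot2^e}-1$. Then
$\Theta A\subset\Psi A$. If $\Theta A\ne0$, it surjects onto $\FF_2$, and Lemma
\ref{lem=tocol} gives a $2$--coloring whose mixed points have multiplicity
divisible by $2^{e+1}$. This contradicts Proposition \ref{prop=two}, and proves
(iii).

\subsection{Proof of Theorem \ref{thm=half}}

Let $B$ be the set of points of multiplicity at least $3$. By hypothesis,
\begin{equation}\label{eq=half}
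\sum_Bm_P(m_P-1)\le n(n-1)/2 .
\end{equation}
Since $m_P^2\le\frac32m_P(m_P-1)$, the set $B$ is sparse. Corollary \ref{cor=ann},
with $\Theta=t-1$, gives $(t-1)^2A=0$.

If $(t-1)A\ne0$, Lemma \ref{lem=tocol} provides a $p$--coloring for some $p$. Let
$C$ be its largest color class. Double points are not mixed, so at least half of
the pairs of lines have equal colors. Thus $n(n_2-1)\ge n(n-1)/2$, and $n_2>n_1$.
Set $\alpha=\sum a(a-1)$, so that $\alpha\le n_1^2\le n_1n_2$. Since $a\ge2$, we
have $\sum a^2\le2\alpha$ and $\sum b\le n_1n_2/2$. By the Cauchy--Schwarz
inequality, $\sum b^2\ge n_1^2n_2^2/(2\alpha)$. Therefore
\[
\sum(a+b)(a+b-1)\ \ge\ \frac32n_1n_2+\frac12\Big(\alpha+\frac{n_1^2n_2^2}\alpha\Big)
\ \ge\ \frac32n_1n_2+\frac{n_1^2+n_2^2}2\ >\ \frac{n^2}2 ,
\]
contradicting \eqref{eq=half}. Hence $(t-1)A=0$, and $A\cong\Z^{n-1}$ by
\eqref{eq=coinv}.

\begin{remark}\label{rk=third}
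The proportion $1/2$ cannot be replaced by any number smaller than $1/3$. Consider
a $3$--net dual to three general cosets, of sum zero, of a subgroup of order $d$ in
a smooth cubic. Its monodromy is non-trivial \cite{PS}, and $3\binom d2$ of its
$\binom{3d}2$ pairs of lines meet at double points.
\end{remark}

\section{Arrangements of rank at least four}
\label{sec:rank}

In this section $r\ge4$. A generic linear section of dimension $4$ changes neither
the module $A$ nor the rank two flats, so we assume that $r=4$. The role of
multiplicity $6$ is now played by multiplicity $4$.

\begin{lemma}\label{lem=four}
Any set $B$ of points of multiplicity at least $4$ is sparse. If every proper flat
has fewer than $n/2$ elements, then $\sum_Bm_P^2<n^2$.
\end{lemma}

\begin{proof}
Under the last hypothesis, Proposition \ref{prop=my} applies with unit weights,
and gives
\[
\sum_B\frac{m_P^2}4\le\sum_B\Big(\frac{m_P^2}2-m_P\Big)<\frac{n^2}4 .
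\]
Otherwise, let $T$ be a proper flat with $k\ge n/2$ elements, and set $u=n-k$.
Give weight $u/k\le1$ to the elements of $T$, and weight $1$ to the others. Then
$W=2u$. The flats $P\in B$ contained in $T$ satisfy
$\sum m_P^2\le\frac43\sum m_P(m_P-1)<\frac43k^2$. So they contribute less than
$\frac43u^2$ to $\sum_Bw_P^2$. Any other $P\in B$ has at most one element in $T$,
and $a\ge3$ elements outside $T$. For it, $w_P^2\le(a+1)^2\le\frac83a(a-1)$. These
flats contribute at most $\frac83u^2$. Hence $\sum_Bw_P^2<W^2$.
\end{proof}

\begin{prop}\label{prop=four}
There is no $p$--coloring, for any prime $p$, whose mixed points all have
multiplicity at least $4$.
\end{prop}

\begin{proof}
Suppose there is one. We first show that a proper flat $T\ne\emptyset$ has fewer
than $n/2$ elements. Set $u=n-|T|$. Some element of $T$ and some hyperplane outside
$T$ have different colors. They span a mixed point with only one element in $T$.
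By Lemma \ref{lem=two}(i), its other elements do not all have the same color. So
there are $H,H'\notin T$ of different colors.

The elements of $T$ whose color differs from that of $H$ span distinct mixed
points with $H$. Each of these points contains at least two further hyperplanes
outside $T$. There are thus at most $(u-1)/2$ such elements, and likewise for $H'$.
Hence $|T|<u$, as claimed.

By Lemmas \ref{lem=four} and \ref{lem=two}(iii), we may now choose $C$ with
$s=n_2/n_1>1$. Give weight $1/n_1$ to the elements of $R$ and $1/n_2$ to those of
$C$, so that $W=2$. By Lemma \ref{lem=two}, hyperplanes have weight at most $1/2$,
and proper flats have weight less than $1$. So Proposition \ref{prop=my} applies
to the set of crossings. With $\mu$ and $\rho$ as in the proof of Proposition
\ref{prop=odd}, it gives
\[
\sum\mu\Big[\Big(1-\frac2a\Big)\rho+\Big(1-\frac2b\Big)\frac1\rho\Big]<0 .
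\]
If $b\ge2$, the bracket is non-negative. If $b=1$, then $a\ge3$ and $\rho>3$, so
the bracket exceeds $1-1/3$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm=main}(iv)}

Set $\Theta=t^3-1$. It annihilates $c(N\cap\pi_P)$ when $m_P\le3$. By Lemma
\ref{lem=four} and Corollary \ref{cor=ann}, $(t-1)\Theta A=0$. If $\Theta A\ne0$,
Lemma \ref{lem=tocol} gives a $p$--coloring for some $p$. A mixed point of
multiplicity $3$ would have $p=q=3$, which that lemma excludes. So all mixed
points have multiplicity at least $4$, contradicting Proposition \ref{prop=four}.

\subsection{Proof of Corollary \ref{cor=free}}

The order of $t$ on $A$ divides $n$. By Theorem \ref{thm=main} it also divides
$15\cdot2^e$, and it divides $3$ when $r\ge4$. Under either hypothesis of the
corollary, $t$ acts trivially on $A$. By \eqref{eq=coinv}, $A\cong\Z^{n-1}$.

\end{document}
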